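\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{Symbol length in the Brauer group\\ and generic splitting in degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the symbol length of algebras of prime exponent, up to extensions
of degree prime to the exponent. A Brauer class of exponent $p$ and index $p^m$
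becomes a sum of $p^{m-1}$ symbols over such an extension, and this bound is
optimal for all $p$ and $m$. A refinement shows that every $p$-primary Galois
cohomology class of degree three, not only a symbol, has a $p$-generic
splitting variety. It follows that a quadratic form in $I^4$ becomes, over an
extension of odd degree, a sum of a number of Pfister forms bounded in terms of
its dimension alone.
\end{abstract}

\section{Introduction}

The powers $I^r$ of the fundamental ideal of the Witt ring are generated by
Pfister forms, and Galois cohomology is generated by symbols \cite{MS,V2,V3}.
How many generators does a given element need? The divided powers studied by
Kahn \cite{Kahn} and Totaro \cite{To} give lower bounds, since the $k$-th
divided power vanishes on a sum of fewer than $k$ symbols. This paper gives a
sharp answer in degree two and finiteness theorems in degrees three and four,
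all up to extensions of degree prime to $p$.

Throughout, $p$ is a prime and all fields have characteristic $\ne p$. A field
is \emph{$p$-special} if all its finite extensions have $p$-power degree. Such
a field contains $\mu_p$. Every field has a \emph{$p$-special closure}: a
$p$-special extension that is a union of finite extensions of degree prime to
$p$. When $\mu_p\subset F$ we identify $\mu_p=\Z/p$ and write
$H^i(F)=H^i(F,\Z/p)$, so that $H^2(F)=\mathrm{Br}(F)[p]$.

\subsection*{Symbol length}

The symbol length problem \cite[\S3]{ABGV} asks how many symbols are needed to
express a class in $H^2(F)$ of index $p^m$. For $p=2$ and $m=1,2,3$ the answers
are $1,2,4$, by Albert, Tignol \cite{Ti} and Amitsur--Rowen--Tignol \cite{ART}.
For general $m$, the lower bounds known to me are linear in $m$ and come from
indecomposable algebras \cite{Jac,Kar}. The general upper bound of Matzri
\cite{Ma}, for fields containing a $C_r$-field, is doubly exponential in $m$.
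In characteristic $p$, which we exclude, Florence \cite{Fl} proved the upper
bound $p^m-1$.

\begin{thmx}\label{A}
Let $m\ge1$.
\begin{enumerate}
\item Every class in $\mathrm{Br}(F)[p]$ of index dividing $p^m$ becomes a sum
of $p^{m-1}$ symbols over a finite extension of $F$ of degree prime to $p$.
\item The generic class of this kind over $\C$ is not a sum of fewer than
$p^{m-1}$ symbols, either over its field of definition or over any extension of
degree prime to $p$.
\end{enumerate}
\end{thmx}

Part (1) follows from the case $\chi=0$ of the next theorem, a quantitative
form of Hilbert's Theorem 90 for $K_2$.

\begin{thmx}\label{B}
Let $F$ be $p$-special, let $\beta\in H^2(F)$ have index dividing $p^m$ with
$m\geq 1$, and let $\chi\in H^1(F)$ satisfy $\chi\cup\beta=0$. Then there are
$a_j,b_j\in H^1(F)$ with
\[
\beta=\sum_{j=1}^{p^{m-1}}a_j\cup b_j,\qquad \chi\cup a_j=0\ \text{ for all }j.
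\]
\end{thmx}

\subsection*{Generic splitting}

Brauer classes have generic splitting varieties, the Severi--Brauer varieties.
Symbols of any degree have $p$-generic splitting varieties, Rost's norm
varieties \cite{Ro,SJ}. Krashen \cite{Kr} treated degree two classes with
coefficients of multiplicative type. For non-symbols of degree three I know
only of special cases, such as the Rost invariants of certain groups of low
rank \cite{Gar}.

\begin{thmx}\label{C}
For every field $F$ and every $\alpha\in H^3(F,\Q_p/\Z_p(2))$ there is a smooth
geometrically integral $F$-variety $X$ such that, for every field $E\supset F$,
\[
\alpha_E=0\iff X_E\text{ has a closed point of degree prime to }p.
\]
In characteristic zero $X$ can be taken projective.
\end{thmx}

\subsection*{Pfister numbers}

Brosnan, Reichstein and Vistoli \cite{BRV} asked whether the number of $r$-fold
Pfister forms needed to express a form in $I^r$ is bounded in terms of its
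dimension, independently of the field. This is known for $r\le3$ and open for
every $r\ge4$; see \cite{HOR} for the current state. We settle the first open
case up to extensions of odd degree.

\begin{thmx}\label{D}
For every $d$ there is a number $c(d)$ with the following property. Every
$d$-dimensional quadratic form in $I^4(F)$, over any field $F$ of
characteristic $\neq 2$, becomes Witt equivalent over some extension of odd
degree to a signed sum of at most $c(d)$ four-fold Pfister forms.
\end{thmx}

I do not remove the prime-to-$p$ extensions from Theorems \ref{A}(1), \ref{C}
and \ref{D}, and I do not prove the analogues for $H^4$ or $I^5$.

\subsection*{Method}

The presentations in Theorem \ref{B} correspond to rational points on a
quotient $X/H$, where $X$ is a product of Severi--Brauer varieties and $H$ is
an elementary abelian $p$-group. If there is no such point, every
$H$-equivariant characteristic number of $X$ vanishes in a Morava $K$-theory of
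large height. This is in the spirit of the degree formulas of Rost \cite{Ro}
and Levine--Morel \cite{LM}. We exhibit a nonzero characteristic number. To
compute it we evaluate at the torsion points of a Lubin--Tate group, as in the
character theory of Hopkins--Kuhn--Ravenel \cite{HKR}. This reduces the
question to an explicit sum over a finite field. The lower bound is in the
spirit of Karpenko's work on generic Severi--Brauer varieties \cite{Kar}.

\section{Preliminaries}

Fix $m\ge1$ and put $n=p^m$ and $N=n/p$. In this section $\mu_p\subset F$. A
bar denotes base change to an algebraic closure.

\subsection{The variety of presentations}

Let $1\to\mu_p\to\tilde\Gamma\to\Gamma\to1$ be a central extension of algebraic
groups, and let $W$ be a representation of $\tilde\Gamma$ on which $\mu_p$ acts
by scalar multiplication. Then $\Gamma$ acts on $\PP(W)$ and on $\OO(p)$.

\begin{lemma}\label{lift}
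Let $\tau\to Y$ be a $\Gamma$-torsor with an equivariant map $\tau\to\PP(W)$,
so that $\OO(p)$ descends to a line bundle $\mathcal L$ on $Y$. If
$\mathcal L\cong\mathcal M^{\otimes p}$, then $\tau$ lifts to a
$\tilde\Gamma$-torsor. If $\tilde\Gamma=\mu_p\times\Gamma$, the
$\mu_p$-component of this lift has associated line bundle
$\OO(-1)\otimes\mathcal M$.
\end{lemma}

\begin{proof}
The line bundle $\OO(-1)\otimes\mathcal M$ on $\tau$ is
$\tilde\Gamma$-equivariant, and its $p$-th power is equivariantly trivialized.
The vectors with $p$-th power $1$ form the required torsor.
\end{proof}

Over a field the hypothesis on $\mathcal L$ is automatic. Conversely, if a
torsor over a field lifts, then it maps equivariantly to $\PP(W)$, by Hilbert
90. We use two instances.

\emph{The variety $Z$.} Let $H=(\Z/p)^{2N}$, with coordinates
$a_1,\dots,a_N,b_1,\dots,b_N$. An $H$-torsor $\tau$ gives classes
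$a_j,b_j\in H^1$, and we put $\theta(\tau)=\sum a_j\cup b_j$. Let $\tilde H$ be
the central extension of $H$ by $\mu_p$ with cocycle $\sum a_j(g)b_j(g')$, so
that $\theta(\tau)$ is the obstruction to lifting $\tau$. Let $H_0\subset H$ be
the subgroup where all $a_j$ vanish. Its preimage in $\tilde H$ is
$\mu_p\times H_0$. Inducing the tautological character of $\mu_p$ from this
subgroup gives a representation $V$ of $\tilde H$ of dimension $p^N$. The
restriction $V|_{H_0}$ is the regular representation.

Let $G=\GL_n/\mu_p$. The image of $\partial:H^1(F,G)\to H^2(F)$ consists of the
classes of index dividing $n$. Given such a class $\beta$, choose a $G$-torsor
$\sigma$ with $\partial\sigma=-\beta$. Let $Z$ be the twist of
$\PP(V\otimes F^n)$ by $\sigma$. It has dimension $np^N-1$, an action of $H$,
and an $H$-equivariant line bundle $\OO(p)$. For
$\tilde\Gamma=(\tilde H\times\GL_n)/\mu_p$ and $\Gamma=H\times G$, the
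obstruction to lifting $\tau\times\sigma$ is $\theta(\tau)-\beta$.

\emph{The variety $C$.} Let $\chi=(c)\in H^1(F)$ and $L=F[z]/(z^p-c)$. Let
\[
J=\{\lambda z^i:\lambda^pc^i=1\}\subset\GL(L),\qquad C=\PP(L).
\]
The group scheme $J$ is commutative and killed by $p$, and the extension
$0\to\mu_p\to J\to\Z/p\to0$ has class $\pm\chi$. Its connecting maps are
therefore cup product with $\pm\chi$.

Put $X=Z\times C^N$, with $H$ acting on the $j$-th copy of $C$ through $a_j$.

\begin{lemma}\label{points}
For a field $E\supset F$ the following are equivalent.
\begin{enumerate}
\item $\beta_E=\sum_{j=1}^Na_j\cup b_j$ for some $a_j,b_j\in H^1(E)$ with
$\chi\cup a_j=0$.
\item Some $H$-torsor over $E$ maps equivariantly to $X$.
\item $X/H$ has an $E$-point.
\end{enumerate}
\end{lemma}

\begin{proof}
We have just seen that (1) and (2) are equivalent, and (2) implies (3). The
reduced fibre over an $E$-point of $X/H$ is a torsor under a quotient of $H$.
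It lifts to an $H$-torsor, since every surjection from $H$ splits.
\end{proof}

\subsection{A criterion for rational points}

From here to the end of Section \ref{secB}, fields have characteristic zero
unless stated otherwise. Let $\Omega^*$ be algebraic cobordism \cite{LM}. It
has localization sequences, homotopy invariance and the projective bundle
formula. The ring $\Omega^*(\mathrm{Spec}\,F)$ is the Lazard ring
$\LL=\bigoplus_{i\geq 0}\LL_i$, and $\Omega^*\otimes_\LL\Z=\CH^*$. For a
possibly singular variety $T$, the $\LL$-module $\Omega_*(T)$ is generated by
resolutions of the subvarieties of $T$ \cite[\S4.4]{LM}.

Fix a power $q=p^h$ such that
\begin{equation}\label{q}
q-1>\dim X=np^N-1+N(p-1).
\end{equation}
In particular $h\ge N+2$. Let $O$ be the ring of Witt vectors of $\F_q$, and
write $[c]\in O$ for Teichm\"uller representatives. Let $\Phi$ be the
Lubin--Tate formal group law over $O$ with $[p](t)=pt+t^q$ \cite{LT}. By
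uniqueness it has coefficients in $\Z_p$. The maps $t\mapsto[c]t$ are
endomorphisms of $\Phi$, so $\Phi$ involves only monomials of degree $\equiv1$
modulo $q-1$. Hence the classifying map $\LL\to\Z_p$ kills $\LL_i$ for
$0<i<q-1$. Put
\[
A(Y)=\Omega^*(Y)\otimes_\LL\Z_p,\qquad K(Y)=A(Y)/p.
\]

Let $U_e=(\mathbf A^e\smallsetminus0)^{2N}$, with the obvious free action of
$H$, and let $B_e=U_e/H$. This is a product of $2N$ copies of the complement of
the zero section in $\OO(-p)$ over $\PP^{e-1}$. Let $x_j,y_j$ be the first
Chern classes of the characters $a_j,b_j$. By localization, $A(B_e)$ is
$\Z_p[x,y]$ modulo $t^e$ and $[p](t)$ for each variable $t$. Thus
\[
R:=\varprojlim A(B_e)=\Z_p[x,y]/(px_j+x_j^q,\ py_j+y_j^q).
\]
Write $U=U_q$ and $B=B_q$. Then $K(B)=R/p=\F_p[x,y]/(x_j^q,y_j^q)$. Let $\m$ be
its maximal ideal. These rings do not change under extension of $F$.

For an $H$-variety $P$ put $P_H=(P\times U)/H$. If $P$ is smooth and
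projective, write $\int_P:K(P_H)\to K(B)$ for the push-forward.

\begin{lemma}\label{crit}
Let $P$ be a smooth projective $H$-variety, and let $P'\subset P$ be a closed
invariant subset of dimension $<q-1$. Suppose every closed point of $P'/H$ has
degree divisible by $p$. Then $\int_P\gamma=0$ for every $\gamma\in K(P_H)$
that vanishes on $(P\smallsetminus P')_H$.
\end{lemma}

\begin{proof}
Put $T=P'/H$. The composite $\Omega_*(T)\to\LL\to\F_p$ is zero. Indeed, it
kills the generators of dimension $0$ by hypothesis, and it kills the others
because their dimension is less than $q-1$.

By localization, $\gamma$ is a combination of classes of projective morphisms
$Y\to P'_H$ with $Y$ smooth. Such a $Y$ is projective over $B$ and maps to $T$.
Compactify $B$ to the product $B^c$ of the $\PP^1$-bundles
$\PP(\OO\oplus\OO(-p))$. Choose a smooth projective compactification $Y^c$ of
$Y$ that maps to $B^c$ and to $T$. The preimage of $B$ in $Y^c$ is $Y$.

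For $\mu\in K(B^c)$, the degree of $\mu\cdot[Y^c\to B^c]$ is the degree of a
class on $Y^c$. It vanishes because $Y^c$ maps to $T$. The intersection pairing
on the iterated projective bundle $B^c$ is perfect, so $[Y^c\to B^c]=0$ in
$K(B^c)$. Now restrict to $B$.
\end{proof}

\section{The lower bound}

We prove Theorem \ref{A}(2). Let $U_G$ be a dense open subset of a complex
representation of $G$ such that $U_G\to U_G/G$ is a torsor. Let $\sigma$ be its
generic fibre, over $F_0=\C(U_G/G)$. The \emph{generic class} is
$-\partial\sigma$. Let $S$ be the Severi--Brauer variety obtained by twisting
$\PP^{n-1}$ by $\sigma$.

The stabilizer in $G$ of a point of $\PP^{n-1}$ has Levi subgroup
\[
(\mathbf G_m\times\GL_{n-1})/\mu_p\cong\mathbf G_m\times\GL_{n-1},\qquad
(\lambda,g)\mapsto(\lambda^p,\lambda^{-1}g).
\]
So $\CH^*_G(\PP^{n-1})$ is generated by $s=c_1(\OO(p))$ and the Chern classes
$c_i(T)$ of the tangent bundle. This ring surjects onto $\CH^*(S)$, by homotopy
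invariance and localization. By the graded Nakayama lemma, monomials in $s$ and
the $c_i(T)$ span $\Omega^*(S)$ over $\LL$.

Let $W\to S$ be a morphism from a smooth projective $F_0$-variety with
$\dim W<n-N$. Its class has codimension at least $N$, so it is an
$\LL$-combination of such monomials of codimension at least $N$. Pass to
$\bar F_0$, and specialize to the multiplicative formal group law modulo $p$.
The ring becomes $\F_p[\xi]/(\xi^n)$, in which
\[
c(T)=(1+\xi)^n=1,\qquad s=1-(1-\xi)^p=\xi^p.
\]
All these monomials therefore vanish. Hence the Todd genus $\chi(W,\OO_W)$ is
divisible by $p$.

Suppose now that the generic class is a sum of $k$ symbols over a field $E$
with $p\nmid[E:F_0]$. The product of the $k$ corresponding Severi--Brauer
varieties has dimension $k(p-1)$ and admits a rational map to $S$. Resolve this
map to a morphism $W\to S$. As an $F_0$-variety, $W$ has
$\chi(W,\OO_W)=[E:F_0]$. Therefore $k(p-1)\ge n-N=N(p-1)$, that is, $k\ge N$.
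\qed

\section{A nonzero characteristic number}

Let $s=c_1(\OO(p))$ on $Z$. The push-forwards of $s^{N-1}$ along
$(Z\times U_e)/H\to B_e$ define an element
\[
\kappa\in R,
\]
whose image in $K(B)$ is $\int_Zs^{N-1}$. It can be computed over $\bar F$, so
it is independent of $F$ and $\beta$. For $1\le i,j\le N$ put
\[
M_{ij}=y_j^{p^i}-x_j^{p^i-1}y_j,\qquad
\omega_i(x,y)=\sum_j\big(x_jy_j^{p^i}-x_j^{p^i}y_j\big)=\sum_jM_{ij}x_j,\qquad
\Delta=\det M.
\]

\begin{proposition}\label{kappa}
In $K(B)$ we have \textup{(a)} $\m^{\dim Z+1}\kappa=0$ and \textup{(b)}
$\Delta^{p-1}\kappa\ne0$.
\end{proposition}

\begin{proof}[Proof of (a)]
We may take $\beta$ to be the generic class and $F$ a $p$-special closure of
$F_0$. Let $Z'\subset Z$ be the locus of points with nontrivial stabilizer.

We claim that $Z'/H$ has no $F$-point. Otherwise some $H$-torsor $\tau$ maps
equivariantly to $Z^g$ with $g\neq1$, and so $\theta(\tau)=\beta$. The
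components of $Z^g$ correspond to the eigenspaces on $V$ of a lift of $g$. The
group $H$ permutes them cyclically, through the nontrivial character given by
the commutator with $g$. The class of $\tau$ attached to this character is then
zero. So the $2N$ classes $a_j,b_j\in H^1(F)$ are linearly dependent. The cup
product on $H^1(F)$ is alternating because $\C\subset F$. It follows that
$\beta$ is a sum of $N-1$ symbols, contradicting Theorem \ref{A}(2).

On $(Z\smallsetminus Z')_H$ the classes $x_j,y_j$ are pulled back from the
smooth variety $(Z\smallsetminus Z')/H$. So a monomial $\mu$ in these classes
of degree $>\dim Z$ vanishes there. Lemma \ref{crit} gives
$\mu\kappa=\int_Z\mu s^{N-1}=0$.
\end{proof}

For (b), choose $\varpi$ with $\varpi^{q-1}=-p$. The map $c\mapsto\varpi[c]$ is
a group isomorphism from $\F_q$ onto the $p$-torsion of $\Phi$. For
$u,v\in\F_q^N$ we obtain a ring homomorphism
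\[
R\to O[\varpi],\qquad f\mapsto f\ev{u,v}=f(\varpi[u],\varpi[v]).
\]
The sum $\sum_{c\in\F_q}(\varpi[c])^e$ equals $q$ for $e=0$, equals $0$ for
$0<e<q-1$, and equals $-p(q-1)$ for $e=q-1$. Hence
\begin{equation}\label{trace}
\sum_{u,v}f\ev{u,v}\in p^{2N}\Z_p\qquad\text{for all }f\in R.
\end{equation}
To show that $f\notin pR$, it thus suffices to show that this sum has valuation
exactly $2N$. We need three lemmas.

\begin{lemma}\label{Mtilde}
There are $\tilde M_{ij}\in\Z[x,y]$ with the following properties.
\begin{enumerate}
\item $\tilde M_{ij}$ is the sum of a homogeneous polynomial congruent to
$M_{ij}$ modulo $p$ and of terms of degrees $p^i+l(q-1)$ with $l\ge1$.
\item $\big(\sum_j\tilde M_{ij}x_j\big)\ev{u,v}
=\varpi^{p^i+1}\,\omega_i([u],[v])^q$ for all $u,v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega_i=\sum_l\pm w_lz_l^{p^i}$, where $(w_l,z_l)$ runs over the pairs
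$(x_j,y_j)$ and $(y_j,x_j)$. Expand $\omega_i^q$ by the multinomial theorem,
and use that $t^q=t$ on Teichm\"uller representatives. The pure $q$-th powers
give a homogeneous polynomial congruent to $\omega_i$ modulo $p$.

Any other term has exponents $e_l<q$ with $\sum e_l=q$. Write
$e_l=e_l'+p^{h-i}e_l''$ with $0\le e_l'<p^{h-i}$, and put
$c=p^i-\sum e_l''\ge0$. On Teichm\"uller representatives the monomial of this
term agrees with
\[
\prod_lw_l^{e_l}z_l^{p^ie_l'+e_l''},
\]
which has degree $p^i+1+(c+1)(q-1)$. By Legendre's formula, the multinomial
coefficient has valuation
\[
\sum_{r=1}^h\Big(p^{h-r}-\sum_l\lfloor e_l/p^r\rfloor\Big).
\]
All summands are nonnegative, and those with $r=h$ and $r=h-i$ equal $1$ and
$c$. So we may divide the coefficient by $(-p)^{c+1}=\varpi^{(c+1)(q-1)}$.

After these replacements we have a polynomial over $\Z$ whose value at
$\ev{u,v}$ is the right side of (2). Each of its monomials is divisible by some
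$x_j$, so it can be written as $\sum_j\tilde M_{ij}x_j$ with (1) satisfied.
\end{proof}

Put $d=np^N-N$. If $v_1,\dots,v_N\in\F_q$ are linearly independent over $\F_p$,
with span $\Lambda$, define $c_0=c_0(v)$ and $c_1=c_1(v)$ by
\[
\prod_{c\in\Lambda}(t+c)=c_0t+c_1t^p+\cdots.
\]

\begin{lemma}\label{values}
\begin{enumerate}
\item If $\omega_i(u,v)\ne0$ for some $i$, then $\kappa\ev{u,v}=0$.
\item For every $v$ we have $\varpi^d\kappa\ev{0,v}\in p^{2N}O$. If the $v_j$
are linearly independent over $\F_p$, then
\[
p^{-2N}\varpi^d\kappa\ev{0,v}\equiv(-c_1/c_0^{p+1})^N\pmod p.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\bar F$, so $Z=\PP(V^{\oplus n})$. The pair $(u,v)$ defines a
homomorphism from the character group of $H$ to $\F_q$, by $a_j\mapsto u_j$ and
$b_j\mapsto v_j$. Let $\Lambda$ be its image, and let $S\subset H$ be the
annihilator of its kernel. Evaluation at $(u,v)$ factors through restriction to
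the $S$-equivariant theory $A_S$, defined by the same limit as for $H$. It
sends the first Chern classes of the nontrivial characters of $S$ to the
nonzero elements $\varpi[c]$ with $0\ne c\in\Lambda$.

(1) If the commutator pairing vanished on $S$, then $\sum u_j\wedge v_j$ would
be zero in $\bigwedge^2_{\F_p}\F_q$, and all $\omega_i(u,v)$ would vanish. So
the preimage of $S$ in $\tilde H$ is nonabelian, and $S$ has no fixed point on
$Z$. The pairs consisting of a line and a complementary hyperplane form an
affine variety $\tilde Z$, which is an equivariant affine bundle over $Z$.
Embed $\tilde Z$ in a representation of $S$, and project away from the
invariants. This gives an equivariant map $\tilde Z\to W\smallsetminus0$, where
$W$ is a sum of nontrivial characters. Hence the Euler class of $W$ vanishes in
$A_S(Z)$, and so it annihilates $\kappa|_S$. Its value at $(u,v)$ is nonzero.

(2) Now $S\subset H_0$. Let $|S|=p^r$ and $k=np^{N-r}$. The fixed locus $Z^S$
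consists of $p^r$ copies of $\PP^{k-1}$. Let $\xi$ be the ordinary hyperplane
class of one of them. The group $S$ acts trivially on the restriction of
$\OO(p)$, so $s$ restricts to $[p](\xi)=p\xi$, as $k<q$. The Euler class of the
normal bundle evaluates to
\[
\prod_{0\ne c\in\Lambda}(\xi+_\Phi\varpi[c])^k,
\]
which is invertible once $p$ is inverted.

The modules $A_S(Z^S)$ and $A_S(Z)$ are free of the same rank. Push-forward
followed by restriction is multiplication by the Euler class. So both maps
become isomorphisms after evaluating and inverting $p$, and the usual fixed
point formula holds. Push-forward from $\PP^{k-1}$ extracts the coefficient of
$\xi^{k-1}$, since $[\PP^i]$ maps to $0$ in $\Z_p$ for $0<i<k$. Substituting
$\xi=\varpi t$, we get
\[
\varpi^d\kappa\ev{0,v}=p^{r+N-1}\,[t^{k-N}]\,\Pi(t)^{-k},\qquad
\Pi(t)=\prod_{0\ne c\in\Lambda}\frac{\varpi t+_\Phi\varpi[c]}{\varpi},
\]
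where $[t^e]$ denotes the coefficient of $t^e$. The series $\Pi$ is a unit in
$O[[t]]$, and it is congruent to $\prod_{c\ne0}(t+c)$ modulo $p$.

Differentiation gives
\[
[t^{k-N}]\,\Pi^{-k}=\frac{-k}{k-N}\,[t^{k-N}]\Big(\Pi^{-k}\cdot\frac{t\Pi'}{\Pi}\Big),
\qquad\frac{-k}{k-N}=\frac{p^{N-r+1}}{1-p^{N-r+1}}.
\]
This proves the divisibility by $p^{2N}$.

Finally let $r=N$, so that $k=n$, and work modulo $p$. Then
$\Pi^{-n}\equiv c_0^{-n}$ modulo $t^n$. For $e\ge1$, the coefficient of $t^e$
in $t\Pi'/\Pi$ is $-\sum_{c\ne0}c^{-e}$. For $e=p-1$ this coefficient is
$-c_1/c_0$. Since $N$ is a power of $p$, for $e=n-N=(p-1)N$ it is
$(-c_1/c_0)^N$. Multiplying by $c_0^{-pN}$ gives the formula.
\end{proof}

\begin{lemma}\label{sum}
There is a homogeneous polynomial $P\in\F_p[v_1,\dots,v_N]$ of degree
$d-p(p^N-1)$ such that
\[
\sum_v c_0^p\,(c_1/c_0^{p+1})^N\,P(v)=\pm1,
\]
where the sum is over the $\F_p$-linearly independent $v\in\F_q^N$.
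\end{lemma}

\begin{proof}
Let $D_i$ be the monic additive polynomial whose roots are the elements of the
span of $v_1,\dots,v_i$, and put $t_i=D_{i-1}(v_i)$. Then $D_0=t$ and
$D_i=D_{i-1}^p-t_i^{p-1}D_{i-1}$. So $t_i$ is a homogeneous polynomial in $v$
of degree $p^{i-1}$, and $c_0=\pm\prod t_i^{p-1}$. Put
\[
e_i=p^{N+2-i}-1,\qquad P=\prod_{i=1}^Nv_i^{p^{i-1}-1}\,t_i^{e_i-p(p-1)}.
\]
Then $c_0^pP=\pm\prod v_i^{p^{i-1}-1}t_i^{e_i}$ has degree $N(p^{N+1}-1)=d$, as
required.

Write $t^q-t=g^{(i)}(D_i(t))$, where $g^{(i)}(t)=\sum_lg_l^{(i)}t^{p^l}$ has
degree $p^{h-i}$ and set of roots $D_i(\F_q)$. Comparing the coefficients of
$t$ and $t^p$ gives $g_0^{(i)}D_i'(0)=-1$ and $g_1^{(N)}=c_1/c_0^{p+1}$. So we
must evaluate
\begin{equation}\label{thesum}
\sum_v\big(g_1^{(N)}\big)^N\prod_iv_i^{p^{i-1}-1}t_i^{e_i}.
\end{equation}

\emph{A residue operator.} Let $\mathcal P=\F_p[g_0,g_1,\dots]$, with every
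variable in degree $1$. Put
\[
g(t)=\sum_lg_lt^{p^l},\qquad
g_l^*(t)=-t^{-p^{l+1}}\sum_{j\le l}g_jt^{p^j}.
\]
For $f\in\mathcal P$ and $e\ge1$ define
\[
\rho_e(f)=\operatorname{Res}_{t=0}\ t^ef(g_0^*,g_1^*,\dots)\frac{dt}{g(t)}.
\]
We have $g_l^*=r_l-t^{-p^{l+1}}g(t)$, where
$r_l=g_{l+1}+\cdots\in\mathcal P[[t]]$. Since $t^ef(r)/g(t)$ has no pole at
$0$, the element $\rho_e(f)$ is the residue of $t^e(f(g^*)-f(r))/g(t)$. It
follows that $\rho_e$ maps $\mathcal P$ to itself and lowers degrees by one.

We claim that for $e=p^{l+1}-1$ and $k\ge1$,
\begin{equation}\label{step}
f\equiv g_l^k\bmod(g_0,\dots,g_{l-1})\quad\Longrightarrow\quad
\rho_e(f)\equiv-g_{l+1}^{k-1}\bmod(g_0,\dots,g_l).
\end{equation}
Indeed, for $j<l$ we have
$\rho_e(g_jf_1)=-\sum_{i\le j}g_i\,\rho_{e+p^i-p^{j+1}}(f_1)$, and all the
indices of $\rho$ here are at least $1$. Moreover
\[
t^e\,\frac{(g_l^*)^k-r_l^k}{g(t)}=-\frac1t\sum_{i=0}^{k-1}(g_l^*)^ir_l^{k-1-i},
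\]
and $g_l^*\equiv0$ modulo $(g_0,\dots,g_l)$. This proves \eqref{step}.

\emph{Summing over one variable.} Fix independent $v_1,\dots,v_{i-1}$, and let
$v_i$ range over the complement of their span. We show that
\begin{equation}\label{onevar}
\sum_{v_i}v_i^{p^{i-1}-1}\,t_i^{e_i}\,f(g^{(i)})=\rho_{e_i}(f)(g^{(i-1)}).
\end{equation}
Specialize $g$ to $g^{(i-1)}$. From $g(t)=g^{(i)}(t^p-t_i^{p-1}t)$, a
telescoping sum gives $g_l^{(i)}=g_l^*(t_i)$. The element $t_i$ ranges over the
nonzero roots of $g$. For a given $t_i$, the $v_i$ are the roots of
$D_{i-1}(t)-t_i$. By Lagrange's identity, the sum of $v_i^{p^{i-1}-1}$ over
these roots is $D_{i-1}'(0)=-1/g_0$.

Since $g'(t)=g_0$, the left side of \eqref{onevar} is therefore minus the sum
of the residues of $t^{e_i}f(g^*)\,dt/g(t)$ at the nonzero roots of $g$. There
is no residue at infinity, because $e_i\le\deg g-2$. The residue theorem gives
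\eqref{onevar}.

Summing over $v_N,\dots,v_1$ in turn, we find that \eqref{thesum} equals
$\rho_{e_1}\cdots\rho_{e_N}(g_1^N)$, an element of $\mathcal P$ of degree zero.
By \eqref{step}, applied with $l=1,\dots,N$, it equals $(-1)^N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kappa}(b)]
Lift $P$ to a homogeneous polynomial $\tilde P$ over $\Z$, and put
\[
f=\kappa\cdot(\det\tilde M)^{p-1}\cdot\tilde P(y)\in R.
\]
For given $(u,v)$, the matrix $\hat M_{ij}=\varpi^{-p^i}\tilde M_{ij}\ev{u,v}$
has entries in $O$ and reduces to $M(u,v)$. It satisfies
$\sum_j\hat M_{ij}[u_j]=\omega_i([u],[v])^q$. There are three cases.
\begin{itemize}
\item If some $\omega_i(u,v)\ne0$, then $f\ev{u,v}=0$ by Lemma \ref{values}(1).
\item If all $\omega_i(u,v)=0$ and $u\ne0$, then Cramer's rule gives
$p^q\mid\det\hat M$. So $p^{2N+1}$ divides $f\ev{u,v}$.
\item If $u=0$, then
$f\ev{0,v}=\varpi^d\kappa\ev{0,v}\,(\det\hat M)^{p-1}\tilde P([v])$ lies in
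$p^{2N}O$. Here $\Delta(0,v)$ is the $p$-th power of the Moore determinant of
$v$. So $\Delta(0,v)=0$ if the $v_j$ are dependent, and
$\Delta(0,v)^{p-1}=(-1)^Nc_0^p$ otherwise.
\end{itemize}
Lemmas \ref{values}(2) and \ref{sum} now give
$\sum_{u,v}f\ev{u,v}\equiv\pm p^{2N}$ modulo $p^{2N+1}$. By \eqref{trace},
$f\notin pR$. Hence $(\det\tilde M)^{p-1}\kappa\ne0$ in $K(B)$. Finally,
$\det\tilde M\equiv\Delta$ modulo $\m^{q-1}$, and $\m^{q-1}\kappa=0$ by part
(a).
\end{proof}

In characteristic zero, Theorem \ref{A}(1) already follows from $\kappa\ne0$
and Lemma \ref{crit}, applied to $P'=P=Z$. This argument does not use the
Merkurjev--Suslin theorem.

\section{Proof of Theorem \ref{B}}\label{secB}

The hypothesis $\chi\cup\beta=0$ will produce a class of degree two on a
variety over $X_H$. We first show how such a class gives cobordism classes. The
corresponding classes in Chow groups appear in \cite{Gu}. What we need in
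addition is control of the higher terms.

\begin{lemma}\label{char}
Let $Y$ be a smooth, quasi-projective, geometrically connected $F$-variety, and
let $\eta\in H^2_{\mathrm{\acute et}}(Y,\Z/p)$. Suppose that
$\bar\eta=\theta(\tau)$ for an $H$-torsor $\tau$ on $\bar Y$, with Chern
classes $x'_j,y'_j$. Then for $1\le i\le N$ there is $\Upsilon_i\in K(Y)$ whose
image in $K(\bar Y)$ is
\[
\pm\omega_i(x',y')+f_i(x',y'),
\]
where $f_i$ is a polynomial over $\F_p$ all of whose monomials have degree at
least $q$.
\end{lemma}

\begin{proof}
By Jouanolou's device we may assume that $Y$ is affine. A \emph{twisted bundle}
is a vector bundle on the $\mu_p$-gerbe of $\eta$ on which $\mu_p$ acts by
scalar multiplication. A twisted bundle of rank $k$ defines a torsor on $Y$
under $G_k=\GL_k/\mu_p$. On an affine scheme every torsion class in
$H^2(-,\mathbf G_m)$ comes from an Azumaya algebra \cite{Ga}. So there is a
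nonzero twisted bundle $\mathcal E$.

On $\bar Y$, the torsor $\tau$ and the representation $V$ give another twisted
bundle $\mathcal V$. The bundle $\mathcal V\otimes\mathcal V^\vee$ is a sum of
line bundles of order dividing $p$. Its class in $K_0(\bar Y)$ therefore
differs from its rank by a $p$-power torsion element. By Bass's cancellation
theorem, $(\mathcal V\otimes\mathcal V^\vee)^{\oplus p^r}$ is trivial for large
$r$. Choose such an $r$ with $p^r>\dim Y$. Then
\[
\bar{\mathcal E}^{\oplus p^{r+2N}}\cong\mathcal V\otimes\mathcal W,\qquad
\mathcal W=(\mathcal V^\vee\otimes\bar{\mathcal E})^{\oplus p^r}.
\]
Here $\mathcal W$ is an ordinary vector bundle. Its total Chern class in
$K(\bar Y)$ is a $p^r$-th power, so all its positive Chern classes vanish. Let
$k$ be the rank of $\mathcal E'=\mathcal E^{\oplus p^{r+2N}}$.

For smooth varieties, the motivic cohomology group $H^{2,2}(-,\Z/p)$ equals
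$H^2_{\mathrm{\acute et}}(-,\mu_p^{\otimes2})$ \cite{MS,V3}. So we can apply
the Milnor operations \cite{V1} to the universal obstruction class $\eta_k$ on
$BG_k$. This gives
\[
Q_iQ_0\eta_k\in\CH^{p^i+1}(BG_k)/p.
\]
Represent this class by an invariant cycle in a representation of $G_k$, and
resolve its components equivariantly. By twisting and homotopy invariance, we
obtain a characteristic class of $G_k$-torsors with values in $\Omega^{p^i+1}$.
It is compatible with pull-backs and field extensions. Let $\Upsilon_i$ be its
value on $\mathcal E'$.

Over $\bar F$, the torsor of $\mathcal E'$ is induced from the pair
$(\tau,\mathcal W)$. This pair is pulled back from $B_e\times\mathrm{Gr}$, for
a large $e$ and a Grassmannian $\mathrm{Gr}$. So $\bar\Upsilon_i$ is a
polynomial over $\LL$ in $x'$, $y'$ and the Chern classes of $\mathcal W$,
homogeneous of codimension $p^i+1$. In $K(\bar Y)$ the terms involving
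$\mathcal W$ vanish, and so do the terms with coefficients in $\LL_l$ for
$0<l<q-1$. The terms with $l\ge q-1$ give $f_i$.

The terms with $l=0$ can be read off in $\CH^*(\bar B_e)/p$. Over $\bar F$ the
$Q_i$ are derivations, with $Q_ia_j=x_j^{p^i}$, $Q_ib_j=y_j^{p^i}$ and
$Q_ix_j=Q_iy_j=0$. Hence $Q_iQ_0\big(\sum a_jb_j\big)=\omega_i(x,y)$.
\end{proof}

We now prove Theorem \ref{B} in characteristic zero. We construct a class in
$K(X_H)$, defined over $F$, whose integral is nonzero.

\emph{Step 1: adjoining roots.} The bundles $\OO(p)$ on the factors
$Z,C,\dots,C$ give line bundles $\mathcal L_0,\dots,\mathcal L_N$ on $X_H$,
with first Chern classes $s_0=s,s_1,\dots,s_N$. Choose $e>\dim X_H$. Let $Y$ be
the $\mathbf G_m^{N+1}$-torsor over $X_H\times(\PP^{qe-1})^{N+1}$ that
trivializes the bundles $\mathcal L_j^{-1}\otimes\OO_j(p)$. On $Y$, each
$\mathcal L_j$ has the $p$-th root $\OO_j(1)$.

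Put $\varepsilon_j=c_1(\OO_j(1))$. Localization and the projective bundle
formula give
\[
K(Y)=K(X_H)[\varepsilon_0,\dots,\varepsilon_N]/(\varepsilon_j^q-s_j),
\]
since the relations $\varepsilon_j^{qe}=0$ follow from $s_j^e=0$. Thus $K(Y)$
is free over $K(X_H)$ on the monomials in the $\varepsilon_j$ with exponents
less than $q$. The same holds over $\bar F$.

\emph{Step 2: using the hypothesis.} By Lemma \ref{lift}, on $Y$ we have
$\sum a_j\cup b_j=\beta$, and each $a_j$ lifts to a class
$\tilde a_j\in H^1(Y,J)$. Since $\chi\cup\beta=0$, the class $\beta$ lifts to
some $\tilde\beta\in H^2(F,J)$. The class
\[
\sum\tilde a_j\cup b_j-\tilde\beta\in H^2(Y,J)
\]
maps to zero in $H^2(Y,\Z/p)$. So it comes from a class
$\eta\in H^2(Y,\mu_p)$.

Over $\bar F$, choose a splitting $J=\mu_p\times\Z/p$. Projecting to $\mu_p$
gives $\bar\eta=\sum a_j'\cup b_j$, where $a_j'$ is the $\mu_p$-component of
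$\tilde a_j$. The splitting identifies $\bar C$ with the projective space of
the regular representation of $\Z/p$. Let $\xi_j$ be the equivariant hyperplane
class on the $j$-th copy. Then $s_j=\xi_j^q$ for $j\ge1$. By Lemma \ref{lift},
the Chern class of $a_j'$ is $\varepsilon_j-_\Phi\xi_j$.

Apply Lemma \ref{char}, and let $\Upsilon\in K(X_H)$ be the coefficient of the
basis element $1$ in $\prod_{i=1}^N\Upsilon_i^{p-1}$. The polynomial
$\prod\omega_i^{p-1}$ has degree less than $q$, by \eqref{q}. Therefore
\begin{equation}\label{ups}
\bar\Upsilon=\prod_{i=1}^N\omega_i(\xi,y)^{p-1}
+(\text{monomials in $\xi,y$ of degree}\ge q).
\end{equation}
In particular, $\bar\Upsilon$ is pulled back from $(\bar C^N)_H$.

\emph{Step 3: integrating.} Since $X_H=Z_H\times_B(C^N)_H$, we have
\[
\int_Xs^{N-1}\Upsilon=\kappa\cdot\int_{\bar C^N}\bar\Upsilon.
\]
The integral over $\bar C^N$ of a monomial of degree $k$ lies in
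$\m^{k-N(p-1)}$. It agrees with the integral in Chow groups modulo $p$, up to
terms whose degree is larger by at least $q-1$.

In Chow groups modulo $p$ we have $\xi_j^p=x_j^{p-1}\xi_j$, so
$\omega_i(\xi,y)=\sum_jM_{ij}\xi_j$. The Chow integral of the first term of
\eqref{ups} is therefore the coefficient of $(\xi_1\cdots\xi_N)^{p-1}$ in
$\prod_i\big(\sum_jM_{ij}\xi_j\big)^{p-1}$. This coefficient is $\Delta^{p-1}$,
an identity due to Glynn. To see it, note that $\GL_N$ acts on the
one-dimensional top degree part of $\F_p[\xi]/(\xi_1^p,\dots,\xi_N^p)$ by a
character of degree $N(p-1)$, which must be $\det^{p-1}$.

Thus $\int_{\bar C^N}\bar\Upsilon\equiv\Delta^{p-1}$ modulo $\m^{q-N(p-1)}$. By
\eqref{q} we have $q-N(p-1)>\dim Z$. Proposition \ref{kappa} now gives
\[
\int_Xs^{N-1}\Upsilon=\Delta^{p-1}\kappa\ne0.
\]
By Lemma \ref{crit}, $X/H$ has a closed point of degree prime to $p$. Since $F$
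is $p$-special, this point is rational. Lemma \ref{points} completes the proof
in characteristic zero.

\emph{Positive characteristic.} Theorem \ref{B} is a statement about the
absolute Galois group of $F$, because the index of $\beta$ is the least index
of an open subgroup on which $\beta$ vanishes. A $p$-special field $F$ of
characteristic $\ell>0$ is perfect. Take a $p$-special closure of the fraction
field of its ring of Witt vectors, and adjoin a compatible system of $p$-power
roots of $\ell$. The result is a field of characteristic zero with the same
absolute Galois group as $F$. \qed

\medskip
Theorem \ref{A}(1) follows by taking $\chi=0$ over a $p$-special closure, and
then descending to a finite subextension.

\section{Generic splitting varieties}

We prove Theorem \ref{C}, using the following known facts.
\begin{enumerate}
\item[(i)] The group $H^3(F,\mu_p^{\otimes2})$ is the $p$-torsion subgroup of
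$H^3(F,\Q_p/\Z_p(2))$. If $\mu_p\subset F$, it is generated by symbols
\cite{MS,V3}.
\item[(ii)] Let $\mu_p\subset F$, and let $L/F$ be the cyclic extension defined
by $0\ne\chi\in H^1(F)$. Then the kernel of $H^3(F)\to H^3(L)$ is
$\chi\cup H^2(F)$. For $p$-special $F$ this is \cite[\S5]{V2} combined with
\cite{V3}. The general case follows by corestriction.
\item[(iii)] A $p$-special field is ample: if a smooth geometrically integral
variety over it has a rational point, then its rational points are Zariski
dense (Colliot-Th\'el\`ene; see \cite{Jar}).
\end{enumerate}

Call a smooth, quasi-projective, geometrically integral $F$-variety $Y$
\emph{admissible} for $\alpha$ if $Y(E)\neq\emptyset$ for every $p$-special
field $E\supset F$ with $\alpha_E=0$. Call it \emph{good} if moreover
$\alpha_{F(Y)}=0$.

A good variety satisfies Theorem \ref{C}. Indeed, if $\alpha_E=0$, then $Y$ has
a point over a $p$-special closure of $E$. Conversely, if $Y$ has a point over
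a field $E'$, then $E'(Y)$ embeds over $E'$ in an iterated Laurent series
field, and so $\alpha_{E'}=0$. When $[E':E]$ is prime to $p$, this implies
$\alpha_E=0$. A smooth compactification of a good variety is good. So it
suffices to construct a good variety. We use two operations.

\emph{Composition.} Let $Y_1$ be admissible for $\alpha$, and let $Y_2$ be good
for $\alpha_{F(Y_1)}$. Spread $Y_2$ out to a smooth $F$-variety $Y$ over an
open subset of $Y_1$. We claim that $Y$ is good. Let $E$ be $p$-special with
$\alpha_E=0$. By (iii), $Y_1(E)$ is dense, so $F(Y_1)$ embeds over $F$ in an
ultrapower $E^*$ of $E$. The field $E^*$ is $p$-special and splits $\alpha$.
Hence $Y(E^*)\neq\emptyset$, and therefore $Y(E)\ne\emptyset$.

\emph{Weil restriction.} Let $L/F$ be finite and separable, and let $Y'$ be
good for $\alpha_L$. Then $Y=R_{L/F}Y'$ is admissible, because $L\otimes_FE$ is
a product of $p$-special fields when $E$ is $p$-special. Also
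$\alpha_{L(Y)}=0$, because $Y_L$ dominates $Y'$.

A good variety for $p\alpha$ is admissible for $\alpha$. By composition and
induction on the order of $\alpha$, we may assume $p\alpha=0$. By Weil
restriction from $F(\mu_p)$, which has degree prime to $p$, we may assume
$\mu_p\subset F$. By (i), $\alpha$ is then a sum of symbols, and we use
induction on their number.

One of the symbols is killed by a cyclic extension $L/F$ of degree $p$, with
character $\chi$. By induction $\alpha_L$ has a good variety. By composition,
we may replace $F$ by the function field of its Weil restriction. Then
$\alpha_L=0$, so $\alpha=\chi\cup\beta$ by (ii).

Choose $n=p^m$ divisible by the index of $\beta$, and form $X=Z\times C^N$ and
$X_H=(X\times U)/H$. These constructions, and Lemma \ref{points}, are valid in
any characteristic $\ne p$. Every $H$-torsor over a field maps equivariantly to
$U$. So $X_H$ has an $E$-point exactly when the conditions of Lemma
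\ref{points} hold over $E$. They imply $\alpha_E=0$, and by Theorem \ref{B} the
converse holds when $E$ is $p$-special. Hence $X_H$ is good. \qed

\section{Pfister numbers}

Write $k_j(F)=K_j^M(F)/p$. When $\mu_p\subset F$ this group is $H^j(F)$
\cite{V2,V3}.

\begin{proposition}\label{ultra}
Let $F=\prod F_i/\mathcal U$ be an ultraproduct of $p$-special fields. The
natural map $k_j(F)\to\prod k_j(F_i)/\mathcal U$ is injective for $j\le3$.
\end{proposition}

\begin{proof}
For $j\le2$ this follows from \L o\'s's theorem. Indeed, being a $p$-th power
is a first-order condition, and so is the splitting of a tensor product of a
given number of symbol algebras.

Suppose that $\alpha\ne0$ lies in the kernel for $j=3$. The field $F$ is
$p$-special, so $\alpha$ is killed by a finite tower of cyclic extensions of
degree $p$. Each field in the tower is an ultraproduct of finite extensions of
the $F_i$. Replace $F$ by the last field in the tower over which $\alpha$ is
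nonzero. By fact (ii) above, we then have $\alpha=\chi\cup\beta$.

Write $\beta$ as a sum of $m\ge1$ symbols. Choosing representatives of their
entries, and of $\chi$, gives classes $\chi_i$ and $\beta_i$ over $F_i$. The
index of $\beta_i$ divides $p^m$, and $\chi_i\cup\beta_i=0$ for almost all $i$.
Theorem \ref{B} gives
\[
\beta_i=\sum_{j=1}^{p^{m-1}}a_{ij}\cup b_{ij},\qquad\chi_i\cup a_{ij}=0.
\]
The number of terms does not depend on $i$, so the $a_{ij}$ and $b_{ij}$ define
classes $a_j,b_j\in H^1(F)$. By the case $j=2$ of the proposition,
$\beta=\sum a_j\cup b_j$ and $\chi\cup a_j=0$. Hence $\alpha=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take $p=2$. It suffices to find a bound over $2$-special fields, since an
identity over a $2$-special closure holds over a finite subextension. Suppose
there is no such bound. Then for each $i\ge1$ there are a $2$-special field
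$F_i$ and a $d$-dimensional form $\varphi_i\in I^4(F_i)$ that is not a signed
sum of at most $i$ four-fold Pfister forms. These define a $d$-dimensional form
$\varphi$ over a nonprincipal ultraproduct $F$ of the $F_i$.

Suppose that $\varphi\in I^j(F)$ for some $j\le3$. An expression of $\varphi$
as a signed sum of $j$-fold Pfister forms amounts to an isometry between two
forms of fixed dimension. So it induces such an expression of $\varphi_i$ for
almost all $i$. Under the isomorphism $I^j/I^{j+1}\cong k_j$ \cite{OVV}, the
class of $\varphi$ in $k_j(F)$ therefore maps to the classes of the
$\varphi_i$, which are zero. By Proposition \ref{ultra},
$\varphi\in I^{j+1}(F)$.

It follows that $\varphi\in I^4(F)$. So $\varphi$ is a signed sum of some
finite number $r$ of four-fold Pfister forms. The same then holds for almost
all $\varphi_i$, which is a contradiction for $i\ge r$.
\end{proof}

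\end{document}
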